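\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\BB}{\mathbb B}
\newcommand{\TT}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
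\newcommand{\m}{\mathfrak m}
\newcommand{\fu}{\mathfrak u}
\newcommand{\Ofl}{\mathcal O^{\flat+}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Frob}{Frob}

\begin{document}

\title[Local-global compatibility without flatness]{Mod $p$ local-global compatibility for Scholze's functor without flatness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We evaluate Scholze's functor for $\GL_n$ on mod $p$ Hecke eigenspaces, assuming only that the global Galois representation is absolutely irreducible. Modulo an explicit Serre class of degenerate representations, the value in the middle degree is the local Galois representation tensored with a non-degenerate representation of the division algebra. This removes the flatness, vanishing, strong irreducibility and multiplicity hypotheses from the work of Liu and Liu--Qian, at the cost of an error term which cannot be avoided already for $n=2$.
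\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

There is still no mod $p$ local Langlands correspondence for $\GL_n$ over a general $p$-adic field, but the functor that Scholze \cite{Sch18} built from the Lubin--Tate tower is a local candidate for one direction of it. A basic test is to evaluate this functor on Hecke eigenspaces of mod $p$ automorphic forms. Scholze did so for $\GL_2$. For $n>2$, Liu \cite{Liu} and Liu--Qian \cite{LQ} did so under a flatness hypothesis. The aim of this article is to remove that hypothesis, along with the other auxiliary ones.

Let $L/\Q_p$ have degree $f$, and let $D$ be the central division algebra over $L$ of invariant $1/n$. To an admissible smooth $p$-power torsion representation $\tau$ of $\GL_n(L)$, Scholze attaches admissible representations
\[
\cS^i(\tau)=H^i_{\text{\'et}}(\PP^{n-1}_{\mathbb C_p},\mathcal F_\tau)
\]
of $D^\times$, with a commuting action of $\Gal_L$.

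Our global context is that of \cite{Liu}, recalled in Section \ref{s:global}. Thus $n>2$, and $\pi$ is the $\GL_n(L)$-representation on $\Q_p/\Z_p$-valued automorphic forms for a definite unitary similitude group. The space $\rho=\cS^{n-1}(\pi)$ is the middle cohomology of a tower of $p$-adically uniformized Shimura varieties $\Sh_{U'}$. Let $\m$ be an automorphic maximal ideal of the Hecke algebra, with residue field $\F$ and absolutely irreducible Galois representation $\bar\sigma$. We study the natural map
\[
i_*:\cS^{n-1}(\pi[\m])\longrightarrow \rho[\m].
\]
Liu makes three further assumptions:
\begin{itemize}
\item[(a)] the $\m$-part of the cohomology of $\Sh_{U'}$ lies in degree $n-1$;
\item[(b)] the automorphic lifts of $\bar\sigma$ are strongly irreducible;
\item[(c)] $\pi_\m^\vee$ is flat over the big Hecke algebra.
\end{itemize}
He proves that $i_*$ is then injective, with non-zero source and $\bar\sigma$-typic target \cite[Theorems 1.2 and 1.5, Lemma 7.9]{Liu}. If in addition $\bar\sigma|_{\Gal_L}$ is multiplicity free, Liu and Qian recover it from $\cS^{n-1}(\pi[\m])$ \cite[Theorem 3.8]{LQ}. They leave open whether, without (c), the image of $i_*$ contains every Jordan--H\"older factor of $\bar\sigma|_{\Gal_L}$ and whether $i_*$ is injective. They also point out that in examples of Hu--Wang \cite{HW} with $n=2$, flatness fails and $\cS^1(\pi[\m])$ is not typic \cite[Remark 3.10]{LQ}. So an unconditional statement has to allow an error term.

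The error term is measured as follows. An admissible representation $W$ of $D^\times$ has a characteristic variety $\Ch(W)$, whose dimension is the Gelfand--Kirillov dimension $\dim W$. Its points can be read as families of $n\times n$ matrices (Section \ref{s:char}). Let $\cX_r$ be the locus where all these matrices have an eigenspace of dimension at least $r$. We call $W$ \emph{degenerate} if $\Ch(W)\subseteq\cX_2$. This defines a Serre class. We write $W\equiv W'$ if $W$ and $W'$ are joined by a chain of equivariant maps with degenerate kernels and cokernels.

\begin{theorem}\label{main}
Let $\m$ be automorphic, with $\bar\sigma$ absolutely irreducible.
\begin{enumerate}
\item The representations $\cS^i(\pi[\m])$ for $i<n-1$, and the kernel and cokernel of $i_*$, are degenerate.
\item There is a \emph{non-degenerate} admissible $\F$-representation $\rho_0$ of $D^\times$, of dimension $f\binom n2$, such that
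\[
\cS^{n-1}(\pi[\m])\ \equiv\ \bar\sigma|_{\Gal_L}\otimes_\F\rho_0
\]
as representations of $\Gal_L\times D^\times$.
\item If $H^i(\Sh_{U'},\F_p)_\m=0$ for all $U'$ and all $i\neq n-1$, then $\rho[\m]\cong\bar\sigma\otimes_\F\rho_0$, and the cokernel of $i_*$ has dimension at most $f\binom n2-f$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
Let $W$ be either $\cS^{n-1}(\pi[\m])$ or its image under $i_*$. Then $\bar\sigma|_{\Gal_L}$ embeds in $W$. Let $Y$ be an irreducible component of $\Ch(W)$ not contained in $\cX_2$, and let $m_Y$ denote multiplicity along $Y$. For every finite-dimensional continuous $\F$-representation $V$ of $\Gal_L$,
\[
\dim_\F\Hom_{\Gal_L}(V,\bar\sigma)=n\cdot\frac{m_Y(\Hom_{\Gal_L}(V,W))}{m_Y(W)}.
\]
These numbers determine $\bar\sigma|_{\Gal_L}$ up to isomorphism.
\end{corollary}

This answers the first question of Liu and Qian. It also confirms their expectation \cite[Remark 3.13]{LQ} that multiplicities in $\bar\sigma|_{\Gal_L}$ can be read off from the $D^\times$-action. Nothing is assumed about $p$, $L$ or $\bar\sigma|_{\Gal_L}$. For a different approach to recovering $\bar\sigma|_{\Gal_L}$ from $\pi[\m]$, in generic Fontaine--Laffaille cases, see \cite{LLMPQ}.

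Flatness is replaced by a local statement, valid for $n\ge2$.

\begin{theorem}\label{local}
For every admissible smooth $\F_p$-representation $\tau$ of $\GL_n(L)$ and every $j\geq1$, we have $\Ch(\cS^{n-1-j}(\tau))\subseteq\cX_{j+1}$.
\end{theorem}

Hence $\cS^{n-1}$ is left exact modulo degenerate representations. This helps only if $\rho[\m]$ is not itself degenerate. We show that, up to a degenerate error, its characteristic variety lies in a nilpotent cone and has the full dimension of that cone, while the degenerate part of the cone is smaller.

\begin{remark}
We settle the second question of Liu and Qian only up to degenerate representations. We do not prove that $i_*$ is injective; see Remark \ref{kernel} for a little more. We say nothing about degrees above $n-1$.
\end{remark}

Several ideas come from elsewhere. Theorem \ref{local} is modelled on the exactness of Hecke functors modulo sheaves with irregular singular support, due to F\ae rgeman and Raskin \cite{FR}. Its main step is a characteristic $p$ counterpart of the differential equations found by Pan \cite{Pan22}; see \cite{Pan26} for related results below the middle degree in characteristic $0$. Section \ref{s:nil} carries over to families the method of Sorgdrager \cite{Sor}, who treated Banach representations for $n=2$. It uses infinitesimal characters in families, as introduced by Dospinescu, Pa\v sk\=unas and Schraen \cite{DPS}. Proposition \ref{cone} is a variant of the dimension count for twisted nilpotent cones in \cite{CL}, and Lemma \ref{semisimple} is a variant of the criterion of Fayad and Nekov\'a\v r \cite{FN}.

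Section \ref{s:global} fixes the global setup, and Section \ref{s:char} treats characteristic varieties. After recalling the Lubin--Tate tower in Section \ref{s:review}, we prove Theorem \ref{local} in Section \ref{s:van}. Section \ref{s:nil} gives a nilpotence criterion, and Section \ref{s:lgc} contains the proofs of Theorem \ref{main} and Corollary \ref{cor}. Throughout, $d=n-1$.

\section{Global setup}\label{s:global}

We use the data of \cite[\S\S2--3]{Liu}. So $K=FE_0$ is a CM field, with $F$ totally real and $E_0$ imaginary quadratic. The place $\mathfrak p\mid p$ of $F$ splits in $K$, and $L=F_{\mathfrak p}$. The unitary similitude group $\tilde G$ over $F$ comes from a division algebra over $K$. It has signature $(1,n-1)$ at one real place, is definite at the others, and satisfies $\tilde G(F_{\mathfrak p})=D^\times\times L^\times$. Its definite inner form $G'$ satisfies $G'(F_{\mathfrak p})=\GL_n(L)\times L^\times$ and agrees with $\tilde G$ at the other finite places.

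Fix a neat level $C^{\mathfrak p}$ away from $\mathfrak p$. For $U'\subset D^\times$ compact open, $\Sh_{U'}$ is the Shimura variety of level $U'\times\cO_L^\times\times C^{\mathfrak p}$. It is smooth and projective of dimension $d$, and its cohomology is always taken over $\bar K$. Put
\[
\pi=C^0\bigl(G'(F)\backslash G'(\mathbb A_{F,f})/\cO_L^\times C^{\mathfrak p},\Q_p/\Z_p\bigr),\qquad \bar\pi=\pi[p].
\]

Let $\mathcal P$ be the set of places of $K$ above those rational primes, outside a finite set of bad primes, which split in $E_0$. Let $\TT$ be the tensor product of the spherical Hecke $\Z_p$-algebras of $\tilde G$ at the places below $\mathcal P$. This is the algebra of \cite{Liu} with the similitude operators adjoined. We include them because they record the twist by a character which occurs in the Galois action on cohomology. For $w\in\mathcal P$, let $H_w\in\TT[X]$ be the Hecke polynomial. It is monic of degree $n$.

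\begin{assumption}\label{ass}
The maximal ideal $\m\subset\TT$ has finite residue field $\F$ and is automorphic, that is, $H^d(\Sh_{U'},\Q_p)_\m\ne0$ for some $U'$. The representation $\bar\sigma:\Gal_K\to\GL_n(\F)$ in which $\Frob_w$ has characteristic polynomial $H_w\bmod\m$ is absolutely irreducible.
\end{assumption}

By the congruences in the proof of \cite[Corollary 6.7]{Liu}, $\m$ is automorphic as soon as $\pi[\m]\neq0$. We need two known results.

\begin{theorem}[{\cite[Proposition 5.3, Theorem 5.4]{Liu}}]\label{unif}
There are $\TT\times\Gal_L\times D^\times$-equivariant isomorphisms
\[
\cS^i(\pi)\cong\varinjlim_{U'}H^i(\Sh_{U'},\Q_p/\Z_p),\qquad
\cS^i(\bar\pi)\cong\varinjlim_{U'}H^i(\Sh_{U'},\F_p).
\]
\end{theorem}

Fix $L\subset\bar\Q_p$. Let $V_\lambda$ run through the irreducible algebraic $\bar\Q_p$-representations of $D^\times/L^\times$, viewed as a group over $\Q_p$. Write $(\lambda_1,\dots,\lambda_n)$ for the component of $\lambda$ at the fixed embedding.

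\begin{theorem}\label{classical}
The space $H^i(\Sh_{U'},V_\lambda)_\m$ vanishes for $i\ne d$. For $i=d$, the algebra $\TT$ acts semisimply on it, and $H_w(\Frob_w)=0$ for $w\in\mathcal P$. For each eigensystem $x$ in it, all Jordan--H\"older factors of the $x$-eigenspace are isomorphic to one $n$-dimensional representation $\sigma_x$, in which $\Frob_w$ has characteristic polynomial $x(H_w)$. The restriction $\sigma_x|_{\Gal_L}$ is Hodge--Tate. Its weights at the fixed embedding are the numbers $\mu_i=\lambda_i+n-i$, up to a translation and a sign fixed by conventions.
\end{theorem}

See \cite{Kot92} and \cite[VI.2.7, VII.1.8, VII.1.9]{HT}. For the congruence relation see \cite{Wed} and, for all good primes, \cite{DHKZ1,DHKZ2}. These facts are usually stated for the subgroup with rational similitude factor. As in \cite[\S2]{Liu} they apply to $\tilde G$, whose Shimura varieties have finite \'etale covers by unions of central twists of those for the subgroup.

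Call $\lambda$ \emph{generic} if the differences $\mu_i-\mu_j$ $(i\neq j)$ are pairwise distinct and if, for each transitive subgroup of $S_n$, the translates of $\mu$ span $\Q^n/\Q(1,\dots,1)$. This is a non-empty Zariski open condition.

\begin{lemma}\label{semisimple}
If $\lambda$ is generic, each $x$-eigenspace in $H^d(\Sh_{U'},V_\lambda)_\m$ is a direct sum of copies of $\sigma_x$.
\end{lemma}

\begin{proof}
Let $\mathcal G$ be the group generated by the scalars and the Zariski closure of $\sigma_x(\Gal_K)$. It acts irreducibly, so it is reductive. By Sen's theorem \cite{Sen73} it contains the cocharacter $\mu$, which we diagonalize. A maximal torus $\mathcal T\ni\mu$ of $\mathcal G$ is then diagonal. Its normalizer consists of monomial matrices and meets every component of $\mathcal G$. Let $\mathcal W\subseteq S_n$ be the resulting permutation group.

As the $\mu_i-\mu_j$ are distinct, each root space of $\mathcal G$ is spanned by an elementary matrix $E_{ij}$, and then $(ij)\in\mathcal W$. So every $\mathcal W$-orbit of basis vectors spans a $\mathcal G$-stable subspace, and $\mathcal W$ is transitive. By genericity, $\mathcal T$ is the full diagonal torus. Every coset of this torus in the monomial matrices contains matrices with distinct eigenvalues. Such matrices are therefore dense in $\mathcal G$, and in the Zariski closure of $\sigma_x(\Gal_K)$.

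If the lemma fails, the eigenspace has a subquotient which is a non-trivial deformation $\tilde\sigma$ of $\sigma_x$ to $\bar\Q_p[\varepsilon]/\varepsilon^2$. By the congruence relation and Chebotarev's theorem, the characteristic polynomial of $\sigma_x(g)$ kills $\tilde\sigma(g)$ for all $g$. When this polynomial is separable, it follows that $\tr\tilde\sigma(g)=\tr\sigma_x(g)$. By Zariski density the equality holds for all $g$. Then $\tilde\sigma$ is trivial by \cite{Car}, a contradiction.
\end{proof}

\section{Characteristic varieties}\label{s:char}

Normalize valuations by $v(p)=1$. Let $e$ be the ramification index of $L$, let $k_L$ be its residue field, and put $N=ne$. Choose an unramified extension $L_n\subset D$ of degree $n$, with residue field $k_n$. Choose a uniformizer $\Pi$ of $D$ normalizing $L_n$, with $\varpi=\Pi^n\in L$. Fix $a\ge2$ and set
\[
\fu=p^a\cO_D,\qquad U_m=1+p^m\fu,\qquad U=U_0,\qquad \Lambda=\F_p[[U]].
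\]

Choose $\delta\in L^\times$ so that $\Pi^{1-N}\cO_D$ is the lattice dual to $\fu$ for the pairing $\tr_{L/\Q_p}(\delta\,\mathrm{trd}(XY))$. Let $(\beta_l)$ be a $\Z_p$-basis of $W(k_n)$. The elements $X_i^*=\beta_l\Pi^{-j}$, indexed by $i=(j,l)$ with $0\le j<N$, form a basis of this lattice. Let $(X_i)$ be the dual basis of $\fu$. The $X_{(j,l)}$ with fixed $j$ give a basis of $\Pi^j\fu/\Pi^{j+1}\fu$. Put
\[
g_i=\exp X_i,\qquad b_i=g_i-1,\qquad w=\tfrac1{p-1}+\tfrac1{2N},\qquad w_i=w+\tfrac jN .
\]
Then $\frac1{p-1}<w_i<\frac p{p-1}$. The function $g\mapsto v(g-1)-a+w$ is a saturated $p$-valuation on $U$, with ordered basis $(g_i)$ and abelian graded Lie algebra. By \cite{Laz}, giving $b_i$ the weight $w_i$ defines a ring filtration on $\Lambda$ with $\gr\Lambda=\F_p[y_i]$, where $y_i$ is the symbol of $b_i$.

For a finitely generated $\Lambda$-module $X$, let $\Ch(X)\subseteq\bar\F_p^{\,n^2f}$ be the support of $\gr X$ for a good filtration. For a finitely generated $\Z_p[[U]]$-module put $\Ch(X)=\Ch(X/p)$. For an admissible representation put $\Ch(W)=\Ch(W^\vee)$. We use the following standard facts.
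\begin{itemize}
\item In a short exact sequence, $\Ch$ of the middle term is the union of the other two. (Over $\Z_p$, note that $X[p]$ has a finite filtration by subquotients of $X/p$.)
\item $\Ch(\Ext^i(X,\Z_p[[U]]))\subseteq-\Ch(X)$.
\item If $pW=0$, then $\dim_{\F_p}W^{U_m}=O(p^{m\dim W})$.
\end{itemize}
Replacing $a$ by $a+1$ replaces $y_i$ by $y_i^p$. This does not change $\Ch(W)$, which is defined over $\F_p$.

For $\kappa:k_L\to\bar\F_p$, index the rows and columns of matrices by the $n$ embeddings $\iota:k_n\to\bar\F_p$ above $\kappa$. Let $P$ be the cyclic permutation matrix given by the action of $\Pi$ on $k_n$. For $\xi=(\xi_{j,l})$ and $u\in\bar\F_p$ put
\[
\Phi_\kappa(\xi,u)=\sum_{j,l}\xi_{j,l}\,u^j\,\mathrm{diag}(\iota(\beta_l))_{\iota}\,P^{-j}.
\]
This identifies $\bar\F_p^{\,n^2f}$ with the product, over $\kappa$, of the spaces of polynomials $\sum_{j<N}u^jD_jP^{-j}$ with $D_j$ diagonal. Let $\kappa_0$ be induced by $L\subset\bar\Q_p$. We identify $D\otimes_L\bar\Q_p$ with $M_n(\bar\Q_p)$ so that $L_n$ is diagonal and $\Pi=\varpi^{1/n}P$.

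\begin{definition}
Let $\cX_r$ (resp.\ $\cN$) be the closed set of those $\xi$ for which $\Phi_\kappa(\xi,u)$ has an eigenspace of dimension at least $r$ (resp.\ is nilpotent) for all $\kappa$ and $u$.
\end{definition}

\begin{lemma}\label{spread}
To prove $\Ch(W)\subseteq\cX_r$ or $\Ch(W)\subseteq\cN$, it suffices to check the defining condition on $\Ch(W)$ for $\kappa=\kappa_0$ and one fixed $u\ne0$.
\end{lemma}

\begin{proof}
The set $\Ch(W)$ is stable under the action of $\mathbb G_m$ defined by the grading. This action rescales $u$ and multiplies $\Phi_\kappa$ by a scalar, which gives the condition for all $u$. The set is also stable under Frobenius, which permutes the $\kappa$ transitively.
\end{proof}

\begin{proposition}\label{cone}
For $1\le r\le n$ we have $\dim(\cN\cap\cX_r)\le f\left(\binom n2-\binom r2\right)$.
\end{proposition}

\begin{proof}
The set is a product over the $f/e$ embeddings $\kappa$. Let $Y$ be an irreducible component of one factor, $\mathbb K$ its function field, and $\Phi\in M_n(\mathbb K[u])$ its generic point. The constant term of $\Phi$ is diagonal and nilpotent, hence zero. Let the group scheme $\mu_n$ act on $\PP^1_{\mathbb K}$, and diagonally on $\mathbb K^n$, so that $u$ and $P$ have weight one. Then $\Phi$ is an invariant section of $\mathfrak g\otimes\mathcal K$, where $\mathfrak g=M_n(\cO_{\PP^1})$ and
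\[
\mathcal K=\cO(-[0]+(N-1)[\infty])\cong\Omega^1(N[\infty]).
\]
The last isomorphism is given by $du/u$ and is equivariant.

Let $\mathfrak q\subset\mathfrak g$ be the subbundle stabilizing the flag of subbundles $\ker\Phi^i$, and let $\mathfrak n=\mathfrak q^\perp$ be its nilradical. Then $\Phi$ is a section of $\mathfrak n\otimes\mathcal K$. As $\rk\ker\Phi\ge r$, we have $\rk\mathfrak n\le\binom n2-\binom r2$. Put
\[
\mathcal J=[\mathfrak g,\Phi]+\mathfrak n\otimes\mathcal K\subset\mathfrak g\otimes\mathcal K.
\]
If $[X,\Phi]\in\mathfrak n\otimes\mathcal K$, then $X$ preserves each $\ker\Phi^i$, by induction on $i$. So $\mathcal J/(\mathfrak n\otimes\mathcal K)\cong\mathfrak g/\mathfrak q\cong\mathfrak n^\vee$. The centralizer of $\Phi$ lies in $\mathfrak q$. Taking orthogonals, $\mathfrak n$ is generically contained in $[\mathfrak g,\Phi]$. Thus the map $\mathfrak g\to\mathcal J$ has torsion cokernel, and $H^1(\mathcal J)=0$. Write $\chi$ for the Euler characteristic of $\mu_n$-invariants. Serre duality gives
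\[
\dim H^0(\mathcal J)^{\mu_n}=\chi(\mathfrak n^\vee)+\chi(\mathfrak n\otimes\mathcal K)
=\chi(\mathfrak n\otimes\Omega^1(N[\infty]))-\chi(\mathfrak n\otimes\Omega^1)=e\rk\mathfrak n .
\]

Let $\partial$ be a derivation of $\mathbb K/\bar\F_p$, extended by $\partial u=0$. Locally on $\PP^1$, write $\Phi=g\Phi'g^{-1}$ with $g$ a frame adapted to the flag. Then $\partial\Phi=[(\partial g)g^{-1},\Phi]+g(\partial\Phi')g^{-1}$ lies in $\mathcal J$. The linear map $\partial\mapsto\partial\Phi\in H^0(\mathcal J)^{\mu_n}$ is injective, since the coefficients of $\Phi$ generate $\mathbb K$. Hence $\dim Y\le e\rk\mathfrak n$.
\end{proof}

We now detect points of $\Ch(W)$ by group cohomology. Let $\xi$ have coordinates in a finite field $\F'$. Let $t$ be a variable and $s=t^{1/(2N(p-1))}$. Consider the Rees ring
\[
\tilde\Lambda=\bigoplus_r t^{-r}\,\mathrm{Fil}^r(\Lambda\otimes\F')\subset(\Lambda\otimes\F')[s^{\pm1}].
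\]
It is noetherian and contains $\Lambda$. We have $\tilde\Lambda/s=\F'[y_i]$, where $y_i$ is the class of $B_i=t^{-w_i}b_i$.

Let $I=I_\xi$ be the injective hull of $\tilde\Lambda/\mathfrak M$, where $\mathfrak M=(s,B_i-\xi_i)$. The ideal $\mathfrak M$ has a centralizing sequence of generators, so it has the Artin--Rees property \cite[\S4.2]{MR}. Therefore $I$ is $\mathfrak M$-power torsion. In particular it is a smooth representation of $U$. It is also $s$-divisible. Call a module \emph{negligible} if a single power of $t$ kills it.

\begin{lemma}\label{test}
Let $W$ be an admissible $\F_p$-representation of $U$. Then $H^i(U,W\otimes I)$ is negligible for $i>0$. For $i=0$ it is negligible if and only if $\xi\notin\Ch(W)$.
\end{lemma}

\begin{proof}
Take a strict resolution $F_\bullet\to W^\vee$ by finite filtered free $\Lambda$-modules. The cohomology is computed by $\Hom_{\tilde\Lambda}(\tilde\Lambda\otimes_\Lambda F_\bullet,I)$. The Rees modules $\tilde F_\bullet$ form a resolution of the Rees module $\tilde X$ of $W^\vee$, and in each degree they are commensurable with $\tilde\Lambda\otimes_\Lambda F_\bullet$. As $I$ is injective, the cohomology is, up to negligible modules, $\Hom_{\tilde\Lambda}(\tilde X,I)$ placed in degree $0$. This module is $s$-power torsion. It is $s$-divisible because $\tilde X$ has no $s$-torsion. So it is negligible exactly when its $s$-torsion $\Hom(\gr W^\vee\otimes\F',I[s])$ vanishes. Since $I[s]$ is the injective hull of the point $\xi$ over $\F'[y_i]$, this means $\xi\notin\Ch(W)$.
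\end{proof}

\section{Review of Scholze's construction}\label{s:review}

Let $C=\mathbb C_p$ and $t=p^\flat\in C^\flat$. Choose compatible rational powers $t^r$ and put $p^r=(t^r)^\sharp$. We have $\Ofl/t=\cO^+/p$.

Let $\cM$ be the infinite level Lubin--Tate space over $C$. By \cite{SW13,SW20}, its points are the injections $x:\cO^n\to\mathcal E=\cO(1/n)$ on the relative Fargues--Fontaine curve of $L$ whose cokernel is a line bundle on the divisor $\infty$. Here $\mathcal End(\mathcal E)=D\otimes_L\cO$. The fibre $x_\infty$ of $x$ at $\infty$ has corank one.
\begin{itemize}
\item The image of $x_\infty$ defines the Gross--Hopkins map $\cM\to\PP^d$, a $\GL_n(L)$-torsor. The sheaf $\mathcal F_\tau$ is obtained from $\tau$ by descent along it.
\item The kernel of $x_\infty$ has a unique generator $\mathbf k(x)$ with last coordinate $1$. Each $\cM/U_m$ is a smooth rigid space, and $\mathbf k$ makes it \'etale over $\mathbb A^d$.
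\end{itemize}

The identification $D\otimes_LC=M_n(C)$ gives a formal model of $\PP^d$, and $U$ acts trivially on its special fibre. The $n$ standard charts of this model are the $\Pi$-translates of the image of the Gross--Hopkins fundamental domain. So over each chart the torsor $\cM$ has a $U$-stable reduction to $J=\GL_n(\cO_L)$; see \cite[\S23]{GH} or \cite[\S3]{Far}. By \cite[Theorem 3.2]{Sch18}, for admissible $\tau$ over $\F_p$ there are almost isomorphisms
\begin{equation}\label{prim}
\cS^i(\tau)\otimes\cO_C/p\longrightarrow H^i(\PP^d,\mathcal F_\tau\otimes\cO^+/p).
\end{equation}

Let $\EE$ be the v-sheaf of sections of $\cO(\infty)$ on the Fargues--Fontaine curve of $\Q_p$. Let $\epsilon=(1,\zeta_p,\dots)$. The map $T\mapsto\log[T]/\log[\epsilon]$ identifies the multiplicative group $1+\cO^{\flat\circ\circ}$ with $\EE$. Taking residues gives an exact sequence
\[
0\to\Q_p\to\EE\xrightarrow{\ \res\ }\cO\to0,\qquad \res(T)=\log T^\sharp .
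\]
For $m\in\Z$ put $\EE_m=\{|T-1|\le|\epsilon^{p^m}-1|\}$. This perfectoid disc is a $p^m\Z_p$-torsor over the disc $\BB_m=\{v(z)\ge m+\frac p{p-1}\}$.

We need two more facts. First, the sheaf $\EE^{(2)}$ of sections of $\cO(2\infty)$ is an extension of $\cO$ by $\EE$. The product of $e,e'\in\EE$ is a section of $\EE^{(2)}$ with image $\res(e)\res(e')$ in $\cO$. Second, if $\frac1{p-1}<w'<\frac p{p-1}$, there is $\varepsilon>0$ such that for all $y\in\Ofl$,
\begin{equation}\label{log}
\res(1+t^{w'}y)\in p^{w'}(y^\sharp+p^\varepsilon\cO^+).
\end{equation}
Indeed, write $1+t^{w'}y$ as the Artin--Hasse exponential of some $y'\equiv t^{w'}y\pmod{t^{2w'}}$. Its residue is $\sum_{k\in\Z}p^{-k}(y'^{p^k})^\sharp$, and $p^kw'-k$ has its unique minimum at $k=0$.

\section{Cohomology below the middle degree}\label{s:van}

Fix $\xi$ and $I=I_\xi$, and view $\F'[s]$ inside $\cO_{C^\flat}$. The matrices $\Xi_{(j,l)}=p^{j/N}X^*_{(j,l)}$ lie in $M_n(\cO_C)$. The reduction of $\sum\xi_i\Xi_i$ is
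\[
\Phi:=\Phi_{\kappa_0}(\xi,u_0),
\]
where $u_0\neq0$ is the reduction of $p^{1/N}/\varpi^{1/n}$. Let $\Sigma\subseteq\PP^d_{\bar\F_p}$ be the set of hyperplanes stable under $\Phi$. Let $\mathcal V\subset\PP^d$ be the preimage of its complement under specialization. For an open $Y\subset\cM/U_{m_0}$ with preimage $\tilde Y\subset\cM$, let $\cL$ be the sheaf on $Y$ obtained from $\Ofl\otimes_{\F'[s]}I$ by descent.

We shall show that $\cL$ has negligible cohomology over $\mathcal V$, by restricting it to small discs. On such discs it is close to a Kummer sheaf, which we treat first.

\begin{lemma}\label{kummer}
For every integer $c\ge1$ there is an integer $c'$ with the following property. Let $m\ge0$ and $q=\epsilon^{p^m}$, and let $\varsigma$ be the automorphism $T\mapsto qT$ of $\EE_m$. Let $A$ be an $\cO_{C^\flat}$-algebra in which $t$ is nilpotent, and let $I'$ be an $A$-module. Let $\eta\in A^\times$ be such that $\eta q^b-1$ divides $(q-1)^c$ for all $b\in\Z[1/p]$. Then $(q-1)^{c'}$ kills the kernel and cokernel of $\eta\varsigma-1$ on $\Ofl(\EE_m)\otimes_{\cO_{C^\flat}} I'$.
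\end{lemma}

\begin{proof}
Put $X=(T-1)/(q-1)$. The ring $\Ofl(\EE_m)$ is the completion of $\cO_{C^\flat}[X^{1/p^\infty}]$. The latter contains $\bigoplus_{0\le b<1}T^b\cO_{C^\flat}[X]$, with quotient killed by $q-1$. So it suffices to treat $\beta\varsigma-1$ on $\cO_{C^\flat}[X]\otimes I'$, where $\beta=\eta q^b$.

Let $\partial=(\varsigma-1)/((q-1)T)$ and $[i]=(q^i-1)/(q-1)$. Take $k=2c+1$, $j=p^k$ and $Q(Z)=\prod_{0\le i<j}(Z-q^i)$. Evaluating on powers of $T$ shows that
\[
Q(\varsigma)=q^{j(j-1)/2}\,T^j\,(q-1)^j\partial^j .
\]
The polynomials $e_r=\prod_{0\le i<r}\frac{T-q^i}{q-1}$ form a basis of $\cO_{C^\flat}[X]$, and $(q-1)\partial e_r=[r]e_{r-1}$. A product of $j$ consecutive $[r]$ is divisible by $[1]\cdots[j]$. In characteristic $p$, this last product has the valuation of $(q-1)^{k(j-j/p)}$, and $k(j-j/p)>cj$. Hence $Q(\varsigma)=(q-1)^{cj+1}h$, with $h$ an endomorphism of $\cO_{C^\flat}[X]$ commuting with $\varsigma$.

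On the kernel and cokernel of $\beta\varsigma-1$, the operator $Q(\varsigma)$ acts as the scalar $Q(\beta^{-1})$, which divides $(q-1)^{cj}$. So there $(q-1)^{cj}=(q-1)^{cj+1}h'$ for some $A$-linear $h'$. As $q-1$ is nilpotent, $(q-1)^{cj}$ acts as zero.
\end{proof}

Let $Y\subset\cM/U_{m_0}$ be an affinoid open, and let $\nu\in\cO(Y)^d\times\{0\}$. For $m$ large there is a map $\alpha:Y\times\BB_m\to Y$ with
\[
\alpha(y,0)=y,\qquad \mathbf k(\alpha(y,z))=\mathbf k(y)+z\nu(y).
\]
This is because $\mathbf k$ is \'etale, so that a lift over $z=0$ spreads out to a neighbourhood.

For $x\in\cM$, the inverse $x^{-1}$ has a simple pole at $\infty$. Its residue is $\mathbf k(x)\otimes\ell(x)$, where $\ell(x)$ is a linear form whose kernel is the image of $x_\infty$. For $x,x'\in\tilde Y$ put
\[
\theta(x',x)=-x'_\infty(\nu(x))\otimes\ell(x),\qquad\theta(x)=\theta(x,x).
\]
These functions take values in $M_n(\cO)=D\otimes_L\cO$, a direct factor of $D\otimes_{\Q_p}\cO$.

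\begin{lemma}\label{linear}
Suppose that $\theta(x',x)\in\fu\otimes_{\Z_p}\cO^+$ on $\tilde Y\times\tilde Y$. Let $R\ge1$. For $m$ large, the torsor $\alpha^*\tilde Y$ over $\tilde Y\times\BB_m$ has a reduction to $U_m$. Under $U_m/U_{m+R}\cong p^m\fu/p^{m+R}\fu$, the quotient of this reduction by $U_{m+R}$ is $\mathcal T/p^{m+R}\fu$, where $\mathcal T$ is the $p^m\fu$-torsor
\[
\mathcal T=\{e\in\fu\otimes_{\Z_p}\EE_m:\ \res e=z\theta(x)\}.
\]
\end{lemma}

\begin{proof}
Let $\mathcal Z_m$ be the total space of the torsor. Its points are triples $(x,z,x')$ with $x'$ above $\alpha(x,z)$. Put $\gamma=x'x^{-1}$. This is a section of $\mathcal End(\mathcal E)(\infty)$, hence of $D\otimes_{\Q_p}\EE$, and $U_{m_0}$ acts on it by left multiplication. Since $x'_\infty$ kills $\mathbf k(x)+z\nu(x)$,
\[
\res\gamma=x'_\infty(\mathbf k(x))\otimes\ell(x)=z\,\theta(x',x).
\]

Write $\mathbf E_m=\fu\otimes\EE_m$. The $\mathcal Z_m$ are quasi-compact and decreasing, and on their intersection $\gamma$ lies in $U_{m_0}$. So for $m$ large, $\gamma$ lies in the open set $1+\mathbf E_{m_0}$ on all of $\mathcal Z_m$. As $\res\gamma\in\fu\otimes\BB_m$, we get
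\[
\gamma\in1+p^{m_0}\fu+\mathbf E_m=U_{m_0}(1+\mathbf E_m).
\]
Thus $\mathcal Z_m^\circ=\{\gamma\in1+\mathbf E_m\}$ is a reduction to $U_m$.

The $\mathcal Z_m^\circ$ are again quasi-compact and decreasing, and $x'=x$ on their intersection. So for $m$ large we have $\theta(x',x)-\theta(x)\in p^R\fu\otimes\cO^+$ on $\mathcal Z_m^\circ$. Then $\gamma-1$ is congruent modulo $\mathbf E_{m+R}$ to a unique section of $\mathcal T/p^{m+R}\fu$. This map is equivariant for $m\ge R$, because $g\gamma-1\equiv(g-1)+(\gamma-1)\pmod{\mathbf E_{2m}}$ for $g\in U_m$.
\end{proof}

\begin{proposition}\label{nsp}
Let $Y\subset\cM/U$ be a quasi-compact open such that $\tilde Y$ maps into $\mathcal V$. Then every $H^i(Y,\cL)$ is negligible.
\end{proposition}

\begin{proof}
\emph{Step 1: choice of a direction.} Let $x\in\tilde Y$, and lift $\Phi$ to $M_n(\cO_C)$. Over the valuation ring of $x$, choose a unimodular multiple $\ell_0$ of $\ell(x)$. Since $x$ maps into $\mathcal V$, the forms $\ell_0$ and $\ell_0\Phi$ are independent modulo the maximal ideal. So there is an integral vector $v$ with $\ell_0(v)=0$ and $\ell_0(\Phi v)$ a unit. Then $v\otimes\ell_0=\theta(x)$ for some $\nu$ with coordinates in the residue field of $x$, and at $x$ we have
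\begin{equation}\label{elliptic}
\theta\in M_n(\cO^+),\qquad\tr(\Phi\theta)\in(\cO^+)^\times .
\end{equation}
These conditions are open. We can therefore approximate $\nu$ by functions at finite level and have \eqref{elliptic} near $x$.

By quasi-compactness and the \v Cech and Hochschild--Serre spectral sequences, we may assume that $Y$ is affinoid in some $\cM/U_{m_0}$ and that \eqref{elliptic} holds on $\tilde Y$ for some $\nu$. Call the resulting function $\theta_0$. Multiply $\nu$ by a power $p^{k_1}$ so that Lemma \ref{linear} applies, with $\theta=p^{k_1}\theta_0$.

As $\alpha$ has a section, $H^i(Y,\cL)$ is a direct summand of $H^i(Y\times\BB_m,\alpha^*\cL)$. By the Leray spectral sequence for $Y\times\BB_m\to Y$, it suffices to find $m$ and a power of $t$ which kills $H^*(S\times\BB_m,\alpha^*\cL)$ for all affinoid perfectoid $S\to\tilde Y$.

\emph{Step 2: a universal character.} Let $\varphi(y)$ be a linear form in the $y_i$ over $\Ofl(S)$ which reduces modulo $t$ to $\sum_iy_i\tr(\theta_0\Xi_i)\bmod p$. By \eqref{elliptic}, $\varphi(\xi)$ is a unit. Let $S_1$ be the locus $|\varphi|=1$ in the perfectoid unit polydisc over $S$ with coordinates $y_i$. Define a $\Z_p$-linear map
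\[
\chi:\fu\to\EE(S_1),\qquad\chi(X_i)=1+t^{w_i}y_i .
\]
The coefficient of $X_i$ in $\theta$ is $\delta\tr(\theta X_i^*)$. Put
\[
\psi=\sum_i\delta\tr(\theta X_i^*)\res\chi(X_i).
\]
By \eqref{log}, $\psi$ is $\delta p^{k_1+w}$ times a unit of $\cO^+(S_1)$.

On a pro-finite \'etale cover $S_2\to S_1$, choose $\eta\in\EE(S_2)$ with $\res\eta=\psi$. Choose $k\geq0$, independent of $S$, such that $\psi$ lies nowhere in $\BB_k$. For $b\in\Q_p$, the element $\eta^{\pm1}\epsilon^b$ has residue $\pm\psi$, so it lies nowhere in $\EE_k$. Hence $\eta^{\pm1}\epsilon^b-1$ divides $(\epsilon-1)^c$, with $c=p^k$. Raising to the power $p^m$, we see that $\eta^{\pm p^m}$ satisfies the hypothesis of Lemma \ref{kummer} with the same $c$, for every $m$.

Choose $R$ with $p^Rw>(c'+1)p/(p-1)$. Then take $m$ large, independently of $S$, and put $r=p^{m+R}w$. Thus $r>v((q-1)^{c'+1})$.

\emph{Step 3: the coefficients.} We have $g-1\in t^{p^{m'}w}\tilde\Lambda$ for $g\in U_{m'}$. So $U_{m+R}$ acts trivially on $I[t^r]$. Since $[U_m,U_m]\subset U_{2m}$, the commutator of $B_i^{p^m}$ and $B_{i'}^{p^m}$ is divisible by $t^{p^{2m}w-p^m(w_i+w_{i'})}$. For $m$ large these elements therefore commute on $I[t^r]$.

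Let $y_i^{p^m}$ act as $B_i^{p^m}$ on $I_S=\Ofl(S)\otimes_{\F'[s]}I[t^r]$. The operators $y_i^{p^m}-\xi_i^{p^m}$ are locally nilpotent, so $\varphi^{p^m}$ acts invertibly. Thus $I_S$ is a module over
\[
A_0=(\Ofl(S)/t^r)[\,y_i^{p^m},\varphi^{-p^m}].
\]
The ring $\Ofl(S_1)/t^r$ is almost $(\Ofl(S)/t^r)[y_i^{1/p^\infty},\varphi^{-1}]$. So $A=\Ofl(S_2)/t^r$ is almost faithfully flat over $A_0$. The group $\Delta=U_m/U_{m+R}=p^m\fu/p^{m+R}\fu$ acts on $I'=A\otimes_{A_0}I_S$ through $\chi$, because $g_i^{p^m}=1+t^{p^mw_i}B_i^{p^m}$.

\emph{Step 4: comparison with a Kummer sheaf.} Let $\mathcal Q$ be the pullback of $\mathcal T/p^{m+R}\fu$ to $S\times\EE_m$. It is affinoid perfectoid, and it is a $p^m\Z_p\times\Delta$-torsor over $S\times\BB_m$. By Lemma \ref{linear}, the complex $R\Gamma(S\times\BB_m,\alpha^*\cL[t^r])$ is almost
\[
R\Gamma\bigl(p^m\Z_p,(\Ofl(\mathcal Q)\otimes_{\Ofl(S)}I_S)^\Delta\bigr).
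\]
This complex is $A_0$-linear, and base change to $A$ replaces $I_S$ by $I'$. By almost Galois descent, the coefficient module then becomes $\mathcal H\otimes_AI'$. Here $\mathcal H$ is the module of sections over $S_2\times\EE_m$ of the invertible $\Ofl/t^r$-module attached to the $\EE$-torsor $\chi_*\mathcal T$, through $\EE\subset(\Ofl)^\times$.

The map $\sum X_i\otimes e_i\mapsto\sum\chi(X_i)e_i$ identifies $\chi_*\mathcal T$ with the fibre of $\EE^{(2)}\to\cO$ over $z\psi$. The map $e\mapsto\eta e$ identifies the same fibre with the pushout of the torsor $\EE_m\to\BB_m$ along $p^m\Z_p\to\EE$, $b\mapsto\eta^b$. So after base change our complex is almost
\[
\Ofl(\EE_m)\otimes I'\xrightarrow{\ \eta^{\pm p^m}\varsigma-1\ }\Ofl(\EE_m)\otimes I'.
\]
By Lemma \ref{kummer} and almost faithful flatness, $(q-1)^{c'+1}$ kills $H^i(S\times\BB_m,\alpha^*\cL[t^r])$.

As $I$ is divisible, this group surjects onto the $t^r$-torsion of $H^i(S\times\BB_m,\alpha^*\cL)$, which is a $t$-power torsion module. Since $r>v((q-1)^{c'+1})$, the whole module is killed by $(q-1)^{c'+1}$.
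\end{proof}

\begin{lemma}\label{depth}
The fibre of $R\Gamma(\PP^d,\mathcal F_\tau\otimes\cO^+/p)\to R\Gamma(\mathcal V,\mathcal F_\tau\otimes\cO^+/p)$ is almost concentrated in degrees $\ge d-\dim\Sigma$.
\end{lemma}

\begin{proof}
The fibre is the cohomology with supports in $\Sigma$ of the direct image under specialization. So we may work on the open sets $\mathrm{Spf}\,\mathcal A$ of a standard chart, where $\mathcal A=\cO_C\langle(T_i-c_i)^{\pm1}\rangle$ with $c_i\in\cO_C$. There $\mathcal F_\tau$ comes from a $J$-torsor, so it is a union of finite local systems. Adjoin all $p$-power roots of the $T_i-c_i$. By almost purity, the sections of $\mathcal F_\tau\otimes\cO^+/p$ on this cover form an almost flat $\mathcal A/p$-module, compatibly with Zariski localization. The direct image is almost the Koszul complex of $\Z_p^d$ acting on this module, which lies in degrees $\geq0$. Finally, $\mathcal A/p$ is the base change of a smooth $\bar\F_p$-algebra of dimension $d$. So the local cohomology along $\Sigma$ of an almost flat module almost vanishes in degrees below $d-\dim\Sigma$.
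\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Consider the $U$-equivariant sheaf $\mathcal G=\mathcal F_\tau\otimes\Ofl\otimes_{\F'[s]}I$. Forgetting the action, it is a filtered colimit of iterated extensions of $\mathcal F_\tau\otimes\cO^+/p$. So \eqref{prim} and Lemma \ref{depth} extend to $\mathcal G$. In particular, $H^i([\PP^d/U],\mathcal G)$ almost injects into $H^i([\mathcal V/U],\mathcal G)$ for $i<d-\dim\Sigma$.

Let $\mathcal V'$ be an intersection of $\mathcal V$ with some of the standard charts. Then $[\mathcal V'/U]=[Y/J]$ with $Y$ as in Proposition \ref{nsp}. The cohomology of $\mathcal G$ on it is the abutment of $H^*(J,\tau\otimes H^*(Y,\cL))$, so it is negligible in each degree. By the \v Cech spectral sequence the same holds on $[\mathcal V/U]$.

Hence $H^i([\PP^d/U],\mathcal G)$ is negligible for $i<d-\dim\Sigma$. By \eqref{prim}, it is almost the abutment of $H^{i'}(U,\cS^{i''}(\tau)\otimes I)\otimes_{\F'[s]}\cO_{C^\flat}$. Lemma \ref{test} now shows that $\xi\notin\Ch(\cS^i(\tau))$ for these $i$. So if $\xi\in\Ch(\cS^{d-j}(\tau))$, then $\dim\Sigma\ge j$. This says that $\Phi_{\kappa_0}(\xi,u_0)$ has an eigenspace of dimension at least $j+1$. We conclude by Lemma \ref{spread}.
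\end{proof}

\section{Digression on infinitesimal characters and a nilpotence criterion}\label{s:nil}

In this section $\cO$ is the ring of integers of a large finite extension of $L_n(\varpi^{1/n})$, with uniformizer $\varpi_\cO$ and residue field $k_\cO$. Let $\mathscr D(U)$ be the algebra of locally analytic distributions over $\cO[1/p]$.

Consider the matrix $\mathbf X=\sum_iX_i\otimes X_i^*$, with $X_i^*$ viewed in $M_n(\cO[1/p])$. Its entries span the factor $\mathfrak{gl}_n$ of the Lie algebra which belongs to the fixed embedding of $L$. Choose central elements $z_1,\dots,z_n$ of the enveloping algebra of this factor whose leading terms are the coefficients $c_j(\mathbf X)$ of the characteristic polynomial.

\begin{proposition}\label{nilpotent}
Let $\cR=\cO[[t_1,\dots,t_r]][[U]]$. Let $M$ be a $p$-torsion free $\cR$-module which is finitely generated over $\cO[[U]]$. Suppose that each $z_j$ acts on $\mathscr D(U)\otimes_{\cO[[U]]}M$ as a power series $\zeta_j(t_1,\dots,t_r)$ converging on the open unit polydisc. Then
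\[
\Ch\bigl(M/(\varpi_\cO,t_1,\dots,t_r)M\bigr)\subseteq\cN .
\]
\end{proposition}

\begin{proof}
Write $M=\cR^h/\mathcal I$. Give the ordered monomial $\varpi_\cO^it^\beta b^\alpha$ the degree $(i,|\beta|,\sum\alpha_{i'}w_{i'})$, and order degrees lexicographically. This filters $\cR$ by closed ideals indexed by a well-ordered set, and $\gr\cR=k_\cO[\varpi_\cO,t,y]$. Choose $f_1,\dots,f_{h'}\in\mathcal I$ whose symbols generate $\gr\mathcal I$.

Every $x\in\mathcal I$ can be written as $\sum a_if_i$ with $\deg a_if_i\ge\deg x$. Indeed, among such tuples $(a_i)$, those with $\deg(x-\sum a_if_i)\ge\gamma$ form a compact set. It is non-empty for every $\gamma$, by transfinite induction. It follows that homogeneous generators of the relations among the symbols of the $f_i$ lift to relations among the $f_i$. We obtain a filtered complex
\begin{equation}\label{pres}
\cR^{h''}\to\cR^{h'}\to\cR^h
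\end{equation}
with cokernel $M$, whose associated graded complex is exact in the middle.

Now take a rational $\varepsilon>0$ and an integer $k\ge1$. Give $\varpi_\cO$, $t_i$, $b_i$ the real weights $v(\varpi_\cO)$, $\varepsilon$, $w_i/p^k$. On $\cO[[U]]$ this is one of the submultiplicative norms of \cite[\S4]{ST}. Let $\cR_{\varepsilon,k}$ be the completion of $\cR[1/p]$. Commutators in $U$ have strictly larger $p$-valuation than the sum of those of their arguments, so $\gr\cR_{\varepsilon,k}=k_\cO[\varpi_\cO^{\pm1},t,y]$.

A given element of $\cR$ has the same symbol for the real and the lexicographic filtration, provided that $\varepsilon$ is small and $k$ is large in terms of $\varepsilon$. Fix $\varepsilon$ so that this applies to the $f_i$ and to the chosen relations, for all large $k$. The base change of \eqref{pres} to $\cR_{\varepsilon,k}$ is then a complex of complete, discretely filtered modules whose associated graded is exact in the middle. So its second map is strict, and
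\[
\gr(\cR_{\varepsilon,k}\mathcal I)=(\gr\mathcal I)[\varpi_\cO^{-1}].
\]

By hypothesis, $(z_j-\zeta_j)e\in\cR_{\varepsilon,k}\mathcal I$ for every basis vector $e$ of $\cR^h$. The element $X_i=\log(1+b_i)$ has valuation $w_i-k$ and symbol $p^{-k}y_i^{p^k}$. So $\mathbf X$ has valuation $w-k$. After setting $\varpi_\cO=1$, its symbol is a non-zero constant times $\Phi_{\kappa_0}(y^{p^k},u_1)$, where $u_1\neq0$ is independent of $k$. Hence $c_j(\mathbf X)$ has valuation $j(w-k)$. The lower order terms of $z_j$ have valuation at least $-(j-1)k-O(1)$, and the valuation of $\zeta_j$ does not depend on $k$. For large $k$, the symbol of $z_j-\zeta_j$ is therefore a unit times $c_j(\Phi_{\kappa_0}(y^{p^k},u_1))$.

Since $M$ is $p$-torsion free, $\gr\mathcal I$ is extended from the graded module of the image of $\mathcal I$ modulo $\varpi_\cO$. Setting $\varpi_\cO=1$ and $t=0$, we find that $c_j(\Phi_{\kappa_0}(y^{p^k},u_1))$ kills $\gr(M/(\varpi_\cO,t)M)$ for all $j$ and all large $k$. Frobenius orbits of $\bar\F_p$-points are finite, so $\Phi_{\kappa_0}(\xi,u_1)$ is nilpotent at every point $\xi$ of the characteristic variety. Now apply Lemma \ref{spread}.
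\end{proof}

\section{The local-global compatibility}\label{s:lgc}

We return to Assumption \ref{ass}, and take $a$ so large that $H^d(\Sh_U,\Q_p)_\m\ne0$. Admissible representations are artinian, so the common kernel of a family of equivariant operators is cut out by finitely many of them. Consequently the functors $W\mapsto W[\m]$ and $W\mapsto\Hom_{\Gal_L}(V,W)$ respect the relation $\equiv$.

Let $Z=U\cap L^\times$ and $\bar U=U/Z$, a uniform group. Let $\bar U_m$ be the image of $U_m$, and put $\bar\Lambda=\Z_p[[\bar U]]$. The varieties $\Sh_{U_mZ}$ form a $\bar U$-tower over $\Sh_U$. Its completed homology $\tilde H_i$ is computed by a bounded complex $\mathsf C$ of finite free $\bar\Lambda$-modules \cite{CE}. Let $M$ be the quotient of $\tilde H_{d,\m}$ by its $\bar\Lambda$-torsion submodule.

\begin{lemma}\label{compare}
The map $\cS^d(\bar\pi)[\m]\to\rho[\m]$ has degenerate kernel and cokernel, and $\rho[\m]\equiv(M/\m M)^\vee$.
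\end{lemma}

\begin{proof}
By Theorem \ref{local}, $\cS^i(\bar\pi)$ is degenerate for $i<d$. The same then holds for $\cS^i(\pi)$, whose $p$-torsion is a quotient of $\cS^i(\bar\pi)$. The long exact sequence for multiplication by $p$ on $\pi$ gives the first claim.

Put $H^i=\varinjlim_mH^i(\Sh_{U_mZ},\F_p)$. The full tower is a cover of the one at hand, with group a quotient of $Z$. By Theorem \ref{unif} and Hochschild--Serre, $H^i$ is degenerate for $i<d$, and $H^d\equiv\cS^d(\bar\pi)^Z$. At each finite level the centre of $\tilde G$ acts through a ray class group, all of whose elements are represented by Hecke operators at places in $\mathcal P$. So it acts on $\cS^d(\bar\pi)[\m]$ by a character with values in $\F^\times$, and the pro-$p$ group $Z$ acts trivially. Thus $\rho[\m]\equiv H^d[\m]$.

The sequences $0\to\tilde H_i/p\to(H^i)^\vee\to\tilde H_{i-1}[p]\to0$ show that $\tilde H_i$ is degenerate for $i<d$, and that $(H^d)^\vee\equiv\tilde H_d/p$. The Poincar\'e duality spectral sequence \cite{CE} gives a map $\tilde H_d\to\Hom(\tilde H_d,\bar\Lambda)$. Its kernel is filtered by subquotients of the modules $\Ext^i_{\bar\Lambda}(\tilde H_{d-i},\bar\Lambda)$ with $i\ge1$. These are degenerate, since $\Ext$ over $\bar\Lambda$ and over $\Z_p[[U]]$ differ by a shift. The kernel contains the torsion submodule, so $\tilde H_{d,\m}\equiv M$.
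\end{proof}

\begin{proposition}\label{typic}
There is an admissible $\F$-representation $\rho_0$ of $D^\times$ such that $(M/\m M)^\vee\cong\bar\sigma\otimes_\F\rho_0$ and $\Ch(\rho_0)\subseteq\cN$.
\end{proposition}

\begin{proof}
Take $\cO$ as in Section \ref{s:nil}, containing $W(\F)$. Let $V$ run through the right $\bar U$-modules $V_\lambda^*\otimes\Q_p[\bar U/\bar U_m]$ over $\cO[1/p]$, with $\lambda$ generic and $m\geq0$. Then $H_d(V\otimes\mathsf C)$ is dual to $H^d(\Sh_{U_mZ},V_\lambda)$.

A distribution $\beta\in\mathscr D(\bar U)$ that kills every such $V$ is zero. To see this, choose a central element $z\neq0$ of the enveloping algebra that kills all non-generic $V_\lambda^*$. Then $z\beta$ kills all locally algebraic functions, which are dense in the locally analytic ones. So $z\beta=0$, and $\mathscr D(\bar U)$ is a domain \cite[\S4]{ST}.

Let $M_1$ be the image of $\tilde H_{d,\m}$ in $\prod_V\Hom(V,H_d(V\otimes\mathsf C)_\m)$. A cocycle $\phi:\mathsf C_d\to\bar\Lambda$ induces maps $\tilde H_d\to\bar\Lambda$ and $H_d(V\otimes\mathsf C)\to V$. By the previous paragraph, $\phi$ factors through $M_1$. Passing to the skew field of fractions of $\bar\Lambda$, we see that finitely many such $\phi$ embed $M$ in a free module. So $M$ is the quotient of $M_1$ by its torsion.

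Let $\hat\TT$ be the closure of the image of $\TT$ in $\prod_V\mathrm{End}(H_d(V\otimes\mathsf C)_\m)$. It is a profinite local ring with residue field $\F$. It acts on the compact module $M_1$, hence on $M$. By \cite{Car}, the $\sigma_x$ come from a representation $\sigma:\Gal_K\to\GL_n(\hat\TT)$ lifting $\bar\sigma$. The map $\hat\TT[\Gal_K]\to M_n(\hat\TT)$ defined by $\sigma^\vee$ is surjective, and by Lemma \ref{semisimple} its kernel kills $M_1$. Hence $M\cong\sigma^\vee\otimes_{\hat\TT}M_0$ for some module $M_0$, compatibly with $D^\times$. Take $\rho_0=(M_0/\m M_0)^\vee$.

The representation $\sigma$ is unramified outside a finite set of places. So it comes from a noetherian deformation ring of $\bar\sigma$, whose base change to $\cO$ we write as a quotient of $\cO[[t_1,\dots,t_r]]$. The coefficients of the Sen polynomial at the fixed embedding of $L$ are analytic functions on the generic fibre of this ring \cite{Sen88,DPS}. They lift to the open unit polydisc, which is quasi-Stein. The element $z_j$ acts on $V$ by a fixed symmetric polynomial in the $\mu_i$, translated to have sum zero. By Theorem \ref{classical}, there is thus a power series $\zeta_j$ which acts on each $H_d(V\otimes\mathsf C)_\m$ by the scalar through which $z_j$ acts on $V$.

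Extend scalars from $W(\F)$ to $\cO$, and let $x\in\mathscr D(\bar U)\otimes M_1$. Then $v\otimes(z_j-\zeta_j)x$ vanishes in $H_d(V\otimes\mathsf C)$ for all $v\in V$. So each $\phi((z_j-\zeta_j)x)$ kills all $V$, and is zero. As $\mathscr D(\bar U)$ is flat over $\bar\Lambda[1/p]$ \cite[Theorem 5.2]{ST}, the $\phi$ embed $\mathscr D(\bar U)\otimes M=\mathscr D(U)\otimes M$ in a free $\mathscr D(\bar U)$-module. Hence $z_j=\zeta_j$ on it, and Proposition \ref{nilpotent} gives $\Ch(M/\m M)\subseteq\cN$.
\end{proof}

\begin{proposition}\label{large}
We have $\dim\rho_0=f\binom n2$, and $\rho_0$ is not degenerate.
\end{proposition}

\begin{proof}
We use Harris's theorem (see \cite{BLLS}): for a finitely generated $\bar\Lambda$-module $X$, the ratio $\dim_{\Q_p}X_{\bar U_m}[1/p]\,/\,[\bar U:\bar U_m]$ tends to $\rk X$. Apply it to the cokernels of the differentials of the direct summand $\mathsf C_\m$. It shows that
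\[
\rk M=\lim_m\frac{\dim H^d(\Sh_{U_mZ},\Q_p)_\m}{[\bar U:\bar U_m]} .
\]
By Theorem \ref{classical} the numerator is, up to sign, an Euler characteristic of $\mathsf C_\m$. So the ratio is constant, equal to $\dim H^d(\Sh_U,\Q_p)_\m$. Thus $\rk M\geq1$.

The characters of the abelian group $\bar U_m/\bar U_{2m}$ are parametrized, equivariantly for conjugation, by $\mathfrak l/p^m\mathfrak l$. Here $\mathfrak l$ is a lattice in the space of elements of $D$ of reduced trace zero. Suppose that $M$ has $h$ generators. Each character has multiplicity at most $h[\bar U:\bar U_m]$ in $M_{\bar U_{2m}}\otimes\bar\Q_p$. By Harris's theorem, for $m$ large a proportion at least $1/(2h)$ of the characters occur.

Fix a compact set $\Omega\subset\mathfrak l$ of regular semisimple elements, of relative measure greater than $1-1/(2h)$. Then the character attached to some $X\in\Omega$ occurs. The $U$-orbit of $X$ is a submanifold of dimension $f(n^2-n)$. Its image modulo $p^m$ therefore has at least $c\,p^{mf(n^2-n)}$ elements, where $c>0$ depends only on the compact set $\Omega$.

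Choose $x:\hat\TT\to\bar\Q_p$ such that this character occurs in $M_{\bar U_{2m}}\otimes_{\hat\TT,x}\bar\Q_p$. All its conjugates occur there too. By Nakayama's lemma,
\[
\dim_\F(M/\m M)_{\bar U_{2m}}\ge c\,p^{mf(n^2-n)} .
\]
The left side is $O(p^{2m\dim\rho_0})$, so $\dim\rho_0\ge f\binom n2$. Since $\Ch(\rho_0)\subseteq\cN$, Proposition \ref{cone} with $r=1$ gives equality. With $r=2$ it shows that $\Ch(\rho_0)\not\subseteq\cX_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $f_1,\dots,f_r\in\m$ which cut out the $\m$-torsion of both $\bar\pi$ and $\cS^d(\bar\pi)$. They give exact sequences of admissible representations
\begin{equation}\label{ses}
0\to\pi[\m]\to\bar\pi\to Q_1\to0,\qquad0\to Q_1\to\bar\pi^{\oplus r}\to Q_2\to0 .
\end{equation}
The kernel of $\cS^d(\pi[\m])\to\cS^d(\bar\pi)[\m]$ is a quotient of $\cS^{d-1}(Q_1)$. Its cokernel is a subquotient of $\cS^{d-1}(Q_2)$. So (1) follows from Theorem \ref{local} and Lemma \ref{compare}. Part (2) follows from (1), Lemma \ref{compare}, and Propositions \ref{typic} and \ref{large}.

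Under the hypothesis of (3), the complex $\mathsf C_\m$ is a free module placed in degree $d$, and $\cS^i(\bar\pi)_\m=\cS^i(\pi)_\m=0$ for $i<d$. After localizing at $\m$, all the error terms in the proof of Lemma \ref{compare} vanish. Hence $\rho[\m]=(M/\m M)^\vee=\bar\sigma\otimes\rho_0$. The cokernel of $i_*$ is a degenerate quotient of it, so its characteristic variety lies in $\cN\cap\cX_2$. Proposition \ref{cone} gives the bound.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
In both cases $W\equiv\bar\sigma\otimes\rho_0$. So $Y$ exists, and
\[
\Hom_{\Gal_L}(V,W)\equiv\Hom_{\Gal_L}(V,\bar\sigma)\otimes_\F\rho_0 .
\]
The multiplicity $m_Y$ is additive and vanishes on degenerate representations. This gives the formula. By a theorem of Auslander \cite{Aus}, a finite-dimensional module is determined by the dimensions of the spaces of homomorphisms into it from all finite-dimensional modules.

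Finally, $\bar\sigma|_{\Gal_L}$ has finitely many proper quotients $V$. For each of them $\Hom_{\Gal_L}(V,\bar\sigma)$ is strictly smaller than $\mathrm{End}_{\Gal_L}(\bar\sigma)$. By the formula, and since $\dim Y>0$, the subgroup $\Hom_{\Gal_L}(V,W)$ has infinite index in $\Hom_{\Gal_L}(\bar\sigma,W)$. A group is never a finite union of subgroups of infinite index. So some map $\bar\sigma\to W$ is injective.
\end{proof}

\begin{remark}\label{kernel}
Assume the hypothesis of Theorem \ref{main}(3), and replace $\bar\pi$ by $\bar\pi_\m$ in \eqref{ses}. Then $\ker i_*\cong\cS^{d-1}(Q_1)\cong\cS^{d-2}(Q_2)$. So $\Ch(\ker i_*)$ lies in the smaller set $\cX_3$.

For $n=3$ the kernel is finite-dimensional. Indeed, the elements of $\cO_D^\times$ of reduced norm one act trivially on $\cS^0(Q_2)$ by \cite[Proposition 4.7]{Sch18}. The group $Z$ acts trivially on $\pi[\m]$, by the argument of Lemma \ref{compare}, and hence on $\cS^d(\pi[\m])$. Together these generate an open subgroup.
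\end{remark}

\end{document}
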